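# Pathwise uniqueness down to exponent 1/2 for some nonnegative stochastic heat equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(\frac12,1)$ we construct a $\gamma$-Hölder coefficient $\sigma$, bounded above and below by positive multiples of $u^\gamma$, for which nonnegative solutions of $\partial_tX=\frac12\Delta X+\sigma(X)\dot W$ are pathwise unique. Here $W$ is space–time white noise. We also obtain pathwise uniqueness for a $\frac12$-Hölder coefficient with $\sigma(u)=u^{1/2+o(1)}$ at zero. Pathwise uniqueness is known to fail for $\sqrt u$ and for some larger powers, so the Hölder exponent and the order of vanishing of $\sigma$ do not decide the question. The main tool is a shielding estimate: an interval of heights where the noise is moderate bounds the quadratic variation produced at all lower heights, however strong the noise is there.

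## 1. Introduction

This paper concerns nonnegative solutions of the stochastic heat equation
$$\frac{\partial X}{\partial t}=\frac{\Delta X}{2}+\sigma(X)\dot W,\qquad X\ge0,\qquad X_0=f, \tag{1.1}$$
where $W$ is space–time white noise on $\mathbb R_+\times\mathbb R$. We show that pathwise uniqueness can hold for coefficients of exact order $u^\gamma$ for every $\gamma\in(\frac12,1)$. For signed solutions the threshold is $\frac34$.

Informally, $X$ is the density of a population whose members perform Brownian motions and branch critically at rate $\sigma(X)^2/X$. A constant rate, $\sigma(u)=\sqrt u$, gives super-Brownian motion [3, 13].

We now fix the notion of solution. Throughout, $\sigma:\mathbb R_+\to\mathbb R_+$ is continuous, vanishes at $0$ and has at most linear growth. Let $C^+_{\rm tem}$ be the space of continuous $f\ge0$ with $\sup_xe^{-\lambda|x|}f(x)<\infty$ for all $\lambda>0$. Given a filtration $(\mathscr F_t)$ satisfying the usual conditions and an $(\mathscr F_t)$-white noise $W$, a *solution* is an adapted continuous $C^+_{\rm tem}$-valued process that satisfies (1.1) against all test functions in $C_c^\infty(\mathbb R)$.

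Solutions exist on some probability space for every $f\in C^+_{\rm tem}$, and they obey
$$X_t(x)=P_tf(x)+\int_0^t\!\!\int p_{t-s}(x-y)\,\sigma(X_s(y))\,W(ds,dy) \tag{1.2}$$
(Shiga [14], Theorems 2.1 and 2.6). Here $p_t$ is the Brownian transition density and $P_t$ its semigroup. The usual localization and Gronwall argument gives
$$\sup_{t\le t_0}\sup_xe^{-|x|}\,\mathbb E X_t(x)^n<\infty\qquad\text{for all }t_0,n. \tag{1.3}$$
*Pathwise uniqueness* means that, for every $f\in C^+_{\rm tem}$, any two solutions with the same filtration and noise coincide almost surely.

For one-dimensional stochastic differential equations, Yamada and Watanabe [16] proved pathwise uniqueness for $\frac12$-Hölder coefficients. Whether this extends to (1.1) was a long-standing question (Perkins [12], p. 217). For signed solutions, uniqueness holds for $\gamma$-Hölder coefficients when $\gamma>\frac34$ (Mytnik and Perkins [11]) and when $\gamma=\frac34$ (Li, Xiong and Yang [7]). It fails for $|u|^\gamma$ with $\gamma<\frac34$ (Mueller, Mytnik and Perkins [9]).

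For nonnegative solutions, the first counterexamples had an additional immigration term. They are due to Burdzy, Mueller and Perkins [1] for $u^\gamma$ with $\gamma<\frac12$, and to Chen [2] for $\sqrt u$. Li and Sun [6] removed the immigration for $\sqrt u$. The preprint [17] shows that nonuniqueness and uniqueness each persist for an interval of pure powers strictly between $\frac12$ and $\frac34$.

These results suggest that uniqueness for nonnegative solutions requires an exponent bounded away from $\frac12$. Our main theorem shows that it does not.

**Theorem 1 (Pathwise uniqueness).**

*(i) For every $\gamma\in(\frac12,1)$ there is a strictly positive periodic function $h\in C^\infty(\mathbb R)$ such that pathwise uniqueness holds in (1.1) for the $\gamma$-Hölder coefficient*
$$\sigma(u)=u^\gamma h(\log u).$$

*(ii) There is a $\frac12$-Hölder coefficient $\sigma$, strictly positive and locally Lipschitz on $(0,\infty)$, with $\sigma(u)=u^{1/2+o(1)}$ as $u\downarrow0$, for which pathwise uniqueness holds in (1.1).*

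*In both cases (1.1) has a strong solution for every $f\in C^+_{\rm tem}$, and solutions driven by the same noise preserve the order of their initial conditions.*

At each power for which [17] proves nonuniqueness, part (i) gives a comparable coefficient of the same regularity with the opposite answer. Part (ii) allows the branching rate to vanish more slowly than every power of the density, whereas a constant rate gives nonuniqueness by [6].

The coefficients in Theorem 1 are built for the purpose and are not monotone. We do not determine the threshold for the pure powers $u^\gamma$, and we prove nothing for $\gamma<\frac12$.

Here is the heuristic behind the proof. Two solutions can separate only near the boundary of the zero set; the relevance of the size of this boundary was pointed out in [10]. At a height $u$ where $\sigma(u)=\lambda u$, the noise has an effect of relative size one in a box of width $\ell=\lambda^{-2}$ and duration $\ell^2$. Such a box can create a discrepancy of mass $u\ell$. If $N$ boxes meet the boundary at a typical time, the discrepancy created in unit time is
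$$Nu/\ell=N\sigma(u)^2/u .$$
For $\sigma(u)\asymp u^\gamma$, the trivial bound $N\lesssim1/\ell$ makes this small when $\gamma>\frac34$. If the boundary behaves almost like a single point, then $\gamma>\frac12$ is enough.

We force this behavior by letting $\sigma(u)/u$ be constant over long ranges of heights, with abrupt increases between them as $u$ decreases. Within a range the equation is linear. Its fractional moments decay, so low heights occur only near the top of the range. At an abrupt increase, the shielding estimate shows that $N$ grows by a bounded factor, independently of the size of the increase.

Several ingredients have precedents. The decay of fractional moments uses the change of measure known for directed polymers (Lacoin [5]). The repeated halving in Section 3.4 is in the spirit of Mueller [8]. Positivity for the linearized equation also appears in [7]. The picture of a single interface is suggested by Tribe's work [15] on Wright–Fisher noise.

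Section 2 defines the coefficients and reduces Theorem 1 to a quantitative estimate. Section 3 bounds the occupation of small heights, and Section 4 turns this bound into the quantitative estimate. Sections 5 and 6 prove two propositions stated in Section 3.

## 2. Staircase coefficients

### 2.1. A quantitative version of the main theorem

**Definition 2.1.** Let $u_k>0$ and $1\le\lambda_0<\lambda_1<\cdots$ be such that $u_{k+1}\le u_k/4$ and $\lambda_k^2u_k$ is nonincreasing. We call $\sigma$ a *staircase* with heights $(u_k)$ and slopes $(\lambda_k)$ if, for every $k\ge0$:

(a) $\sigma(z)\ge\frac12\lambda_kz$ on $[0,u_k]$;

(b) on $[2u_{k+1},\infty)$ we have $\sigma(z)\le\lambda_kz$, and $\sigma$ is Lipschitz with constant $5\lambda_k$.

Applying (b) on the intervals $[2u_{j+1},2u_j]$, $j\ge k$, gives
$$\sigma(z)^2\le2\lambda_k^2u_k\,z,\qquad z\le2u_k. \tag{2.1}$$

Let $w(x)=1/(\pi\cosh x)$. Then $\int w=1$, $|w''|\le w$ and $w(x+y)\le e^{|y|}w(x)$. For a random field $F$, define the average
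$$\mathsf A[F]=\mathbb E\int_0^\infty\!\!\int F(t,x)\,e^{-t}w(x)\,dx\,dt.$$

**Theorem 2.2.** *Let $q\in(0,\frac14)$. There are constants $C(q)$ and $K(q)\ge2$ with the following property. Let $K\ge K(q)$, and let $\sigma$ be a staircase such that, for all $k\ge k_0$,*
$$K\le\frac{\lambda_{k+1}}{\lambda_k}\le u_k^{-q},\qquad \lambda_{k+1}^2u_{k+1}\le\frac{\lambda_k^2u_k}{K}. \tag{2.2}$$
*If $X$ and $Y$ solve (1.1) with the same noise and $X_0\le Y_0$, then*
$$\mathsf A[(X-Y)^+]\le C(q)\,\lambda_{k_0+1}^2\,K^k\lambda_k^2\,u_k^{1-3q}\qquad\text{for all }k>k_0. \tag{2.3}$$

**Proof of Theorem 1.** In each case we make the left side of (2.3) vanish. Continuity then gives comparison and pathwise uniqueness. Strong existence follows from weak existence and the Yamada–Watanabe theorem in the form of Kurtz [4].

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$ and $|\chi'|\le2$. Given heights and slopes, put
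$$\sigma(z)=z\big[\lambda_{k-1}+(\lambda_k-\lambda_{k-1})\chi(z/u_k)\big],\qquad2u_{k+1}\le z\le2u_k. \tag{2.4}$$
Then $\sigma(z)/z$ is nonincreasing, and $|\sigma'|\le5\lambda_k$ on this interval.

(i) Let $q=(2\gamma-1)/4$ and $K=K(q)$. Choose $L\ge4$ with $\min(L^q,L^{1-\gamma})>K$. Use (2.4) for all $k\in\mathbb Z$, with
$$u_k=L^{-k},\qquad\lambda_k=L^{(1-\gamma)k}.$$
This staircase is smooth on $(0,\infty)$ and satisfies $\sigma(Lz)=L^\gamma\sigma(z)$, so it has the required form. It is $\gamma$-Hölder because $|\sigma'(z)|\le10z^{\gamma-1}$. Condition (2.2) holds for large $k_0$, and the right side of (2.3) is a constant times $(KL^{-q})^k$, which tends to zero.

(ii) Take $1>\gamma_n\downarrow\frac12$ and $q_n=(2\gamma_n-1)/4$. Choose nondecreasing $K_n\ge K(q_n)$, and $L_n\ge4$ with $\min(L_n^{q_n},L_n^{1-\gamma_n})>K_n$. Start from $u_0=\lambda_0=1$ and set
$$u_{k+1}=u_k/L_n,\qquad\lambda_{k+1}=L_n^{1-\gamma_n}\lambda_k\qquad(k_n\le k<k_{n+1}),$$
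using $n=1$ also for $k<k_1$.

We choose $k_1<k_2<\cdots$ successively, subject to two requirements. The first is $L_n\le u_{k_n}^{-q_n}$. It ensures (2.2) with parameters $(q_n,K_n)$ for all $k\ge k_n$. During stage $n$, the corresponding right side of (2.3) is multiplied by $K_nL_n^{-q_n}<1$ at each step. The second requirement is that it be at most $1/n$ at $k=k_{n+1}$.

Define $\sigma$ by (2.4) for $k\ge1$, by $z$ on $[2u_1,1]$, and by $\sqrt z$ on $[1,\infty)$. Theorem 2.2 gives $\mathsf A[(X-Y)^+]=0$. Since $\lambda_k^2u_k\le1$, we have $|\sigma'(z)|\le10z^{-1/2}$ almost everywhere, so $\sigma$ is $\frac12$-Hölder. Finally,
$$\frac{\log\lambda_k}{\log(1/u_k)}\to\frac12,\qquad\frac{\log u_{k+1}}{\log u_k}\to1,$$
and $\lambda_k\le\sigma(z)/z\le\lambda_{k+1}$ on $[u_{k+1},u_k]$. Hence $\sigma(z)=z^{1/2+o(1)}$. ∎

### 2.2. Rescaled solutions

Assume (2.2), fix $k>k_0$, and put
$$\ell=\ell_k=\lambda_k^{-2},\qquad v=u_{k+1}/u_k.$$
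Then $\ell\le K^{-2}$ and $v\le K^{-3}$. The field $u_k^{-1}X_{\ell^2t}(\ell x)$ solves (1.1) with a rescaled white noise and coefficient $\sigma(u_kz)/(\lambda_ku_k)$. We call this working in *step-$k$ units*, and we keep the letters $X,\sigma,W$. By Definition 2.1, (2.1) and (2.2),
$$\begin{aligned}&\sigma(z)\ge z/2\quad(z\le1),&&\sigma(z)\le z\quad(z\ge2v),\\&\sigma(z)\le z/K\quad(z\ge2),\qquad&&\sigma(z)^2\le2z/K\le4v\quad(z\le2v).\end{aligned} \tag{2.5}$$

In these units $\mathsf A$ has weight $\ell^3e^{-\ell^2t}w(\ell x)$, which is almost invariant under shifts. For $F\ge0$ and $s\geq0$,
$$\mathsf A[F(\cdot+s,\cdot+y)]\le e^{s\ell^2+|y|\ell}\,\mathsf A[F]. \tag{2.6}$$
For $0\le F\le1$,
$$\big|\mathsf A[F(\cdot+s,\cdot)]-\mathsf A[F]\big|\le s\ell^2,\qquad\big|\mathsf A[P_sF]-\mathsf A[F]\big|\le s\ell^2. \tag{2.7}$$

## 3. Occupation of small heights

### 3.1. Basic results

Write $m_s=m_s(t,x)=P_sX_t(x)$. Comparing Gaussian kernels gives the Harnack inequality
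$$m_s(t,y)\le\sqrt{r/s}\,\exp\Big(\frac{|x-y|^2}{2(r-s)}\Big)\,m_r(t,x),\qquad0<s<r. \tag{3.1}$$

The *martingale at $(t,x)$ with horizon $r$* is
$$M_s=P_{r-s}X_{t+s}(x),\qquad0\le s\le r.$$
It is continuous, nonnegative and square integrable. It runs from $m_r(t,x)$ to $X_{t+r}(x)$, and
$$d\langle M\rangle_s=\int p_{r-s}(x-y)^2\sigma(X_{t+s}(y))^2\,dy\,ds.$$

**Lemma 3.1.** *Suppose $\sigma(z)^2\le F(z):=z^2+\beta z+c$ with $\beta,c\ge0$. For every stopping time $\zeta\le r$ of $(\mathscr F_{t+s})$,*
$$\mathbb E\Big[\int_\zeta^r\!\!\int p_{r-s}(x-y)^2F(X_{t+s}(y))\,dy\,ds\,\Big|\,\mathscr F_{t+\zeta}\Big]\le C_r\sqrt r\,F(M_\zeta),$$
*where $C_r$ depends only on $r$ and is nondecreasing. In particular,*
$$\mathbb P\Big(\sup_{s\ge\zeta}|M_s-M_\zeta|\ge a\,\Big|\,\mathscr F_{t+\zeta}\Big)\le C_r\sqrt r\,F(M_\zeta)/a^2. \tag{3.2}$$
*Moreover $\mathbb E[X_{t+r}(x)^2\mid\mathscr F_t]\le(1+C_r\sqrt r)F(m_r(t,x))$. This last bound also holds for nonnegative solutions with an added nonpositive drift that satisfy (1.3).*

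**Proof.** By conditioning we may take $t=\zeta=0$. Let $F_0(r,x)=F(P_rX_0(x))$, and let $\mathcal K$ denote space–time convolution with $p^2$. As a function of $y$, the product $p_{r-s}(x-y)p_s(y-z)$ is $p_r(x-z)$ times a Gaussian density of variance $s(r-s)/r$. We use this and Minkowski's inequality for the quadratic term of $F$, and $p_{r-s}\le(r-s)^{-1/2}$ for the other two terms. This gives
$$\int p_{r-s}(x-y)^2F_0(s,y)\,dy\le\Big(\frac r{s(r-s)}\Big)^{1/2}F_0(r,x).$$
By induction,
$$\mathcal K^nF_0(r,x)\le r^{n/2}F_0(r,x)\prod_{j=1}^nB(j/2,1/2),$$
where the beta function $B(j/2,1/2)$ tends to zero as $j\to\infty$.

By (1.2), $\mathbb EF(X)\le F_0+\mathcal K\,\mathbb EF(X)$. This remains true with a nonpositive drift, since then $X$ lies between $0$ and the right side of (1.2). Iterating, and using (1.3) to discard the remainder, gives $\mathbb EF(X)\le\sum_{n\ge0}\mathcal K^nF_0$. Both expectation bounds follow, and (3.2) is Doob's inequality. ∎

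The next two propositions are proved in Sections 5 and 6.

**Proposition 3.2 (Shielding).** *There is an absolute constant $C$ such that, if $v>0$ and $\sigma(z)\le z$ on $[2v,8v]$, then for every bounded stopping time $\zeta$ and every $x$,*
$$\mathbb E\Big[\int_\zeta^{\zeta+1}\!\!\int_{x-1}^{x+1}\sigma(X_s(y))^2\,\mathbf 1_{\{X_s(y)\le2v\}}\,dy\,ds\,\Big|\,\mathscr F_\zeta\Big]\le Cv^2.$$

The bound depends neither on $X_\zeta$ nor on the size of $\sigma$ below $2v$.

**Proposition 3.3 (Decay).** *Let $q\in(0,\frac14)$. For every sufficiently large $T$ there is $\varepsilon\in(0,1/(16\sqrt T)]$ with the following property. If $\sigma(z)\ge z/2$ on $[0,1]$ and $\sigma(z)^2\le z^2+\varepsilon z$ everywhere, then*
$$\mathbb E[m_1(t+T,x)^q\mid\mathscr F_t]\le T^{-1}m_{4T}(t,x)^q\qquad\text{on }\{m_{4T}(t,x)\le\varepsilon\}.$$

### 3.2. Setup

Fix $q$. Choose $T\ge1$ so that Proposition 3.3 applies and $T\ge4c_q^2$, where $c_q$ is the constant in (3.6) below and depends only on $q$. Fix the corresponding $\varepsilon$. We then take $K$ large in terms of $q$; in particular $2/K\le\varepsilon$ and $\ell\sqrt T\le1$.

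The notation $\lesssim$ hides constants that depend only on $q$. They do not depend on $K$, $k$, $\sigma$ or the initial condition.

Let $g(z)=z-2z^2$ for $z\le\frac14$, and $g(z)=\frac18$ for $z\ge\frac14$. In step-$k$ units define
$$\nu=\mathsf A\big[\sigma(X)^2\mathbf 1_{\{X\le2\}}\big],\qquad S=\mathsf A\big[m_1^q\,\mathbf 1_{\{m_1\le1/8\}}\big],$$
$$J(r)=\mathsf A[g(m_r)-g(X)],\qquad G=\nu+|J(32T)|+\ell^2.$$
All of these are finite, and $\nu\le4$. We add a subscript $k$ when the step varies. The ratio $G/\ell$ plays the role of $N$ in the introduction.

**Theorem 3.4.** *For $K$ large and all $k>k_0$,*
$$S_k\lesssim G_k\lesssim\lambda_{k_0+1}^2\,K^ku_k^{-q}\,\ell_k.$$

This follows from two lemmas, proved in Sections 3.3 and 3.4.

**Lemma 3.5.** $S\lesssim G\lesssim\nu+\ell^2$.

**Lemma 3.6.** $\mathsf A[\sigma(X)^2\mathbf 1_{\{X\le2v\}}]\lesssim v^{2-q}G$.

**Proof of Theorem 3.4.** By scaling, $\nu_{k+1}$ equals $(\ell_{k+1}/\ell_k)v^{-2}$ times the average in Lemma 3.6. Put $n_k=1+\nu_k/\ell_k$. The two lemmas give $n_{k+1}\lesssim(u_k/u_{k+1})^qn_k$, and we may assume that $K$ exceeds the implied constant. Now iterate, using $n_{k_0+1}\le5\lambda_{k_0+1}^2$ and $u_{k_0+1}<1$. ∎

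Both lemmas use the fact that $G$ controls changes of height in time and in space.

**Lemma 3.7.** *Let $0<a\le\frac18$. The following bounds hold with constants depending on $q$ and $a$.*

*(a) If $M$ has horizon $r\le32T$, then $\mathsf A[\mathbf 1\{M_s\ge2a\text{ and }M_{s'}\le a\text{ for some }s<s'\}]\lesssim G$.*

*(b) If $1\le r\le8T$ and $0<s\le r$, then $\mathsf A[\mathbf 1\{m_s\le\frac12,\ m_r\ge a\}]\lesssim G$.*

**Proof.** Jensen's inequality and (2.7) give
$$-r\ell^2\le J(r)\le J(32T)+32T\ell^2,\qquad r\le32T. \tag{3.3}$$
Let $\Theta(z,m)=g(m)+g'(m)(z-m)-g(z)$, which is nonnegative. Since $g''=-4$ on $[0,\frac14)$,
$$\Theta(z,m)\ge2a^2\qquad\text{if }z\le a\text{ and }m\ge2a. \tag{3.4}$$

(a) Let $\zeta$ be the first time that $M\ge2a$, and let $\zeta'$ be the first later time that $M\le a$, both truncated at $r$. Since $g(M)$ is a supermartingale,
$$\mathbb E\,\Theta(M_{\zeta'},M_\zeta)=\mathbb E[g(M_\zeta)-g(M_{\zeta'})]\le\mathbb E[g(M_0)-g(M_r)].$$
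By (2.7), the average of the right side is at most $J(r)+r\ell^2$. Apply (3.3) and (3.4).

(b) Fix $t$, and suppose $m_s(x)\le\frac12$ and $m_r(x)\ge a$. The set
$$\{y:|y-x|\le2\sqrt s,\ X(y)\le1\}$$
has $p_s(x-\cdot)$-measure at least $\frac14$, and hence length at least $\sqrt s/2$. On it, $m_{2r}\ge a/11$ by (3.1). By Fubini's theorem it suffices to bound $\mathsf A[\mathbf 1\{X\le1,\ m_{2r}\ge6a'\}]$, where $a'=a/66$.

The part where $X\ge a'$ is $\lesssim\nu$ by (2.5). If instead $X(y)<a'$ and $m_{2r}(y)\ge6a'$, then (3.1) gives $m_{4r}(x)\ge2a'$ whenever $|x-y|\le1$. Now use (3.4), with $a'$ in place of $a$, in the identity
$$g(m_{4r}(x))-P_{4r}[g(X)](x)=\int p_{4r}(x-y)\,\Theta(X(y),m_{4r}(x))\,dy.$$
The average of the left side is $\lesssim G$ by (2.7) and (3.3). ∎

### 3.3. Proof of Lemma 3.5

Put $S^*=\mathsf A[(1\wedge m_{4T})^q\,\mathbf 1_{\{m_1\le1/8\}}]$.

*Step 1: decay in time.* By (2.7), we may evaluate the integrand of $S$ at time $t+T$ at a cost of $T\ell^2$. We split according to the state at $(t,x)$.

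- If $m_{4T}\le\varepsilon$, then $m_1\le\frac18$ by (3.1). Proposition 3.3 bounds this contribution by $S^*/T$.
- If $m_{4T}>\varepsilon$ and $m_{T+1}\le\frac14$, Lemma 3.7(b) applies.
- If $m_{T+1}>\frac14$, the integrand vanishes unless the martingale with horizon $T+1$ falls to $\frac18$. Lemma 3.7(a) applies.

Hence
$$S\le S^*/T+CG. \tag{3.5}$$

*Step 2: spreading in space.* We claim that
$$S^*\le c_q\sqrt T\,S+CG, \tag{3.6}$$
where $c_q$ does not depend on $T$. Fix $t$, and let $E=\{x:m_1(x)\le\frac18\}$. By (3.1) there is $a=a(T)\in(0,\frac18]$ such that $m_{8T}>a$ within distance $1$ of the closure of $E^c$. Put $E'=E\cap\{m_{8T}>a\}$. Lemma 3.7(b) gives $\mathsf A[\mathbf 1_{E'}]\lesssim G$, so it remains to consider $x\in E\setminus E'$.

The mass of $X_t$ on a unit interval is at most $5m_1(y)$ for each $y$ in that interval. Splitting $\mathbb R$ into unit intervals and using subadditivity of $z\mapsto z^q$, we get
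$$m_{4T}(x)^q\le C\int e^{-q|x-y|^2/(12T)}\,m_1(y)^q\,dy$$
with an absolute constant $C$. Since $\ell\sqrt T\le1$, the average of the integral over $y\in E$ contributes at most $c_q\sqrt T\,S$.

Now let $y\notin E$. By (3.1) and $m_{8T}(x)\le a$,
$$m_1(y)\le a\sqrt{8T}\,e^{|x-y|^2/(14T)}.$$
Moreover, the segment $[x,y]$ contains a unit interval lying in $E'$, namely the one just before the segment first enters $E^c$. The integral over $y\notin E$ is therefore at most
$$C\int e^{-q|x-y|^2/(84T)}\,\big|E'\cap[x,y]\big|\,dy.$$
By Fubini's theorem and (2.6), its average is $\lesssim\mathsf A[\mathbf 1_{E'}]\lesssim G$. This proves (3.6). Since $c_q/\sqrt T\le\frac12$, (3.5) and (3.6) give $S\lesssim G$.

*Step 3: the bound on $G$.* Let $M$ have horizon $r=32T$. By the Itô–Tanaka formula and (2.7),
$$J(r)\le r\ell^2+2\,\mathsf A\Big[\int_0^r\mathbf 1_{\{M_s<1/4\}}\,d\langle M\rangle_s\Big].$$
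The part of $\langle M\rangle$ produced where $X\le2$ contributes $\lesssim\nu$, by (2.6). Elsewhere $\sigma(X)^2\le K^{-2}X^2$. Let $\zeta=\inf\{s:M_s\le\frac14\}$. By Lemma 3.1 with $F(z)=z^2+2z$, this second part contributes
$$\lesssim K^{-2}\,\mathsf A[M_\zeta\mathbf 1_{\{\zeta\le r\}}].$$

Let $H$ be the event that $M$ takes the value $\frac14$. On $\{M_0<\frac14\}$ we have $\zeta=0$, and we apply optional stopping at the first visit to $\frac14$, truncated at $r-1$. This yields
$$\mathbb E[M_\zeta;\zeta\le r]\le\tfrac14\mathbb P(H)+\mathbb E[M_{r-1};M_{r-1}\le\tfrac14].$$
Since $M_{r-1}=m_1(t+r-1,x)$, the average of the last term is
$$\lesssim S+\mathsf A[\mathbf 1_{\{1/8\le m_1\le1/4\}}]\lesssim G,$$
by Step 2 and Lemma 3.7(b). Markov's inequality at the first visit to $\frac14$ gives
$$\tfrac34\mathbb P(H)\le\mathbb P(H,\ M_r\le1)\le\mathbb P(\tfrac18\le M_r\le1)+\mathbb P(H,\ M_r\le\tfrac18).$$
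The averages of these two terms are $\lesssim\nu$ by (2.5) and $\lesssim G$ by Lemma 3.7(a).

Together with (3.3), this gives $G\le C(\nu+\ell^2)+CK^{-2}G$. For large $K$ the last term can be absorbed. ∎

### 3.4. Proof of Lemma 3.6

Fix an absolute constant $\tau\in(0,\frac14]$ with $20\,C_1\sqrt{2\tau}\le\frac14$, where $C_1$ is from Lemma 3.1. Put $b=e^{-1/\tau}/8$. By (3.1),
$$m_s(t,y)\ge4b\,m_{\tau/2}(t,x)\qquad\text{for }\tau\le s\le2\tau,\ |y-x|\le1. \tag{3.7}$$
Take $K$ so large that $\sqrt v\le b$. Define
$$Q(t,x)=\int_{t+\tau}^{t+2\tau}\!\!\int_{x-1}^{x+1}\sigma(X)^2\mathbf 1_{\{X\le2v\}}\,dy\,ds,\qquad\bar Q(t,x)=\mathbb E[Q(t,x)\mid\mathscr F_t].$$
By Proposition 3.2, times before $2\tau$ contribute $\lesssim v^2\ell^2$ to the average in the lemma. Later times contribute $\lesssim\mathsf A[\bar Q]$.

We first show that
$$\bar Q\lesssim v^2\min(1,m_1/v). \tag{3.8}$$
For $m_1\ge v$ this is Proposition 3.2. Otherwise, stop the martingale with horizon $1$ when it reaches $v$. Its expected quadratic variation up to that time is at most $vm_1$. Up to a constant, this quadratic variation dominates the part of $Q$ accumulated so far, because $p_{1-s}(x-y)$ is bounded below on the box. The level $v$ is reached with probability at most $m_1/v$, and Proposition 3.2 bounds the rest of $Q$. This proves (3.8).

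Call $(t,x)$ *interior* if $m_{\tau/2}(t,x)>\frac12$. By (3.8), points with $m_1\le\frac18$ contribute $\lesssim v^{2-q}S$ to $\mathsf A[\bar Q]$. By (3.8) and Lemma 3.7(b), the other non-interior points contribute $\lesssim v^2G$.

Now let $(t,x)$ be interior, and let $s,y$ be as in (3.7). The martingale at $(t,y)$ with horizon $s$ starts above $2b$. To end in $[0,2v]$ it must visit $b$, and then pass from $z$ to $z/2$ for each $z=2^{-i}b\ge\sqrt v$, $i\ge0$. By (3.2) with $F(z)=z^2+4v$, each such passage has conditional probability at most $\frac14$. There are at least $\log_2(b/\sqrt v)$ of them. Hence, given the visit to $b$, the martingale ends in $[0,2v]$ with probability at most $v/b^2$.

Since $\sigma^2\le4v$ on $[0,2v]$, Lemma 3.7(a) and (2.6) show that interior points contribute $\lesssim v^2G$. Adding the three contributions and using $S\lesssim G$ completes the proof. ∎

## 4. Closeness of two solutions

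We use the following positivity result (Shiga [14], Theorems 2.2 and 2.3). If $V$ is a bounded predictable field, the linear equation $\partial_tZ=\frac12\Delta Z+VZ\dot W$ has a unique tempered solution, and nonnegative initial data give nonnegative solutions. By linearity and approximation, this extends to $\mathscr F_r$-measurable data at time $r$ with bounded second moments. Splitting such data into positive and negative parts gives
$$\mathbb E|Z_s|\le P_{s-r}\,\mathbb E|Z_r|,\qquad s\ge r. \tag{4.1}$$

We continue to work in step-$k$ units.

**Lemma 4.1.** *Let $V$ and $\xi$ be bounded predictable fields, with $|V|\le5$ and $\xi=0$ off $[t,t+2\tau]\times[x-1,x+1]$. Let $Z$ solve*
$$\partial_sZ=\tfrac12\Delta Z+(VZ+\xi)\dot W,\qquad Z_0=0.$$
*Then*
$$\mathsf A[|Z|]\lesssim\ell\,e^{-\ell^2t}w(\ell x)\;\mathbb E\Big[\mathbb E\Big[\iint\xi^2\,\Big|\,\mathscr F_t\Big]^{1/2}\Big].$$

**Proof.** Put
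$$I(s)=\mathbb E\Big[\int Z_s(y)^2e^{4|y-x|}dy\,\Big|\,\mathscr F_t\Big],\qquad i(s)=\mathbb E\Big[\int\xi_s(y)^2dy\,\Big|\,\mathscr F_t\Big].$$
Picard iteration shows that $I$ is bounded on $[t,t+1]$. On this interval the Itô isometry gives
$$I(s)\lesssim\int_t^s(s-r)^{-1/2}\big(I(r)+i(r)\big)\,dr.$$
Integrating in $s$ and applying the singular Gronwall lemma, we obtain $\int_t^{t+1}I\lesssim\int i$.

Let $a(s)=\mathbb E\int|Z_s(y)|\,w(\ell y)\,dy$. Since $w(\ell y)\le e^{|y-x|}w(\ell x)$, the Cauchy–Schwarz inequality gives
$$\int_t^{t+1}a(s)\,ds\lesssim w(\ell x)\,\mathbb E\Big[\Big(\int i\Big)^{1/2}\Big].$$
For $s\ge r\ge t+\frac12$, (4.1) and $w''\le w$ give $a(s)\le e^{\ell^2(s-r)/2}a(r)$. Therefore
$$\mathsf A[|Z|]=\ell^3\int_t^\infty e^{-\ell^2s}a(s)\,ds\lesssim\ell\,e^{-\ell^2t}\int_t^{t+1}a(s)\,ds.\qquad∎$$

**Lemma 4.2.** $\mathsf A[\bar Q^{1/2}]\lesssim\lambda_{k_0+1}^2K^ku_k^{-3q}\ell_k$.

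**Proof.** By (3.8) and Lemma 3.7(b), non-interior points contribute $\lesssim S_k+G_k$, and Theorem 3.4 applies.

For the interior points we need a bound on intermediate heights. In step-$j$ units, for $j>k_0$, $0\le s\le1$ and $0<a\le1$,
$$\mathsf A[\mathbf 1_{\{a<m_s\le1/16\}}]\lesssim a^{-q}G_j. \tag{4.2}$$
To see this, use (2.7) to replace $m_s$ by $M_{1-s}$, where $M$ has horizon $1$. On $\{M_0>\frac18\}$ apply Lemma 3.7(a). On $\{M_0\le\frac18\}$, the conditional probability that $M_{1-s}>a$ is at most $(M_0/a)^q$, which contributes $a^{-q}S_j$.

Let $\mu$ be the step-$k$ quantity $m_{\tau/2}$ expressed in the original units. At an interior point, $\mu>u_k/2$. Let $j$ be the smallest index in $\{k_0+1,\dots,k\}$ with $\mu>u_j/16$.

Consider the martingales used at the end of Section 3.4, now in step-$j$ units. They have horizon at most $(\ell_k/\ell_j)^2$ and start above $b/4$, by (3.7). They contribute to $Q$ only if they end at or below $2u_{k+1}/u_j$, which is at most $b/16$ for large $K$. They must then pass from $b/4$ to $b/8$, and from $b/8$ to $b/16$. Two applications of (3.2) with $F(z)=z^2+2z$ give
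$$\bar Q\lesssim(\ell_k/\ell_j)^2.$$

Points with $j=k_0+1$ thus contribute $\lesssim\lambda_{k_0+1}^2\ell_k$. For larger $j$ we have $u_k/2<\mu\le u_{j-1}/16$. By (4.2) at step $j-1$, Theorem 3.4 and (2.2), these points contribute
$$\lesssim\frac{\ell_k}{\ell_j}\Big(\frac{u_{j-1}}{u_k}\Big)^qG_{j-1}\lesssim\lambda_{k_0+1}^2K^{j-1}u_k^{-q}\,\frac{\ell_{j-1}}{\ell_j}\,\ell_k\le\lambda_{k_0+1}^2K^{j-1}u_k^{-3q}\ell_k.$$
Summing over $j\le k$ proves the lemma. ∎

**Proof of Theorem 2.2.** Rescale both solutions to step-$k$ units. Let $\bar\sigma$ equal $\sigma$ on $[2v,\infty)$ and be linear on $[0,2v]$, with $\bar\sigma(0)=0$. Then $\bar\sigma$ is $5$-Lipschitz. By (2.5), $e=\sigma-\bar\sigma$ satisfies $|e|\le\sigma\mathbf 1_{[0,2v]}$. The difference $D=X-Y$ solves
$$\partial_tD=\tfrac12\Delta D+\big(VD+e(X)-e(Y)\big)\dot W,\qquad V=\frac{\bar\sigma(X)-\bar\sigma(Y)}{X-Y}\,\mathbf 1_{\{X\ne Y\}}.$$

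Fix $t_0\in[0,\tau)$ and $x_0\in[0,2)$. Partition space–time into the boxes
$$[t+\tau,t+2\tau]\times[x-1,x+1],\qquad t\in t_0+\tau\mathbb Z_+,\quad x\in x_0+2\mathbb Z,$$
and the initial boxes $[0,t_0+\tau]\times[x-1,x+1]$. With $V$ held fixed, the equation is linear. So $D$ is the sum of the homogeneous solution started from $X_0-Y_0$, which is nonpositive, and of the solutions with sources $e(X)$ and $-e(Y)$ restricted to single boxes. The sum converges in $L^2$ at each point, because $e$ is bounded.

Apply Lemma 4.1 to each box, and then average over $t_0$ and $x_0$. The initial boxes contribute $\lesssim1$ in total, by Proposition 3.2. We obtain
$$\mathsf A[D^+]\lesssim1+\ell^{-2}\Big(\mathsf A\big[(\bar Q^X)^{1/2}\big]+\mathsf A\big[(\bar Q^Y)^{1/2}\big]\Big),$$
where the superscript indicates the solution. By Lemma 4.2, the right side is $\lesssim\lambda_{k_0+1}^2K^ku_k^{-3q}\lambda_k^2$. Returning to the original units multiplies this by $u_k$, which gives (2.3). ∎

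## 5. Proof of Proposition 3.2

Dividing $X$ by $v$, we may assume $v=1$. By shifting and conditioning, we may assume $\zeta=0$ and $x=0$. The plan is to subtract the noise produced at heights between $2$ and $8$, and then to truncate at those heights. The truncated field has no Itô correction, and its gradient term has a favorable sign.

*Step 1: removing the noise at intermediate heights.* Let $\eta=\mathbf 1_{\{2<X<8\}}$ and
$$\Xi_t(y)=\int_0^t\!\!\int p_{t-s}(y-z)\,(\eta\,\sigma(X))(s,z)\,W(ds,dz).$$
Let $\theta$ be the first time that $\sup_{|y|\le3}|\Xi_t(y)|=1$, truncated at $1$. Since $\eta\,\sigma(X)\le8$, the Burkholder inequality and Kolmogorov's criterion give an absolute $\delta>0$ with
$$\mathbb P(\theta\ge\delta)\ge\tfrac12. \tag{5.1}$$
The field $U=X-\Xi$ solves $\partial_tU=\frac12\Delta U+(1-\eta)\sigma(X)\dot W$.

*Step 2: a bounded process.* Choose a smooth concave $\Phi$ with $\Phi(z)=z$ for $z\le4$ and $\Phi'=0$ on $[6,\infty)$. Choose a smooth $\phi$ with $\mathbf 1_{[-3/2,3/2]}\le\phi\le\mathbf 1_{[-2,2]}$. For $n\ge2$, let $\rho_n$ be a smooth even probability density supported in $[-1/n,1/n]$, and put $U^n=\rho_n*U$.

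Let $\theta_n$ be the minimum of $\theta$ and the first time that $|X_t(y)-X_t(y')|\ge\frac12$ for some $y,y'\in[-3,3]$ with $|y-y'|\le2/n$. By continuity, almost surely $\theta_n=\theta$ for all large $n$. For $t<\theta_n$,
$$|U^n_t(y)-X_t(z)|\le\tfrac32\qquad\text{if }|y|\le2\text{ and }|z-y|\le1/n. \tag{5.2}$$

If $\Phi''(U^n_t(y))\ne0$, then (5.2) forces $\eta=1$ on the support of $\rho_n(y-\cdot)$. So the Itô correction for $\Phi(U^n_t(y))$ vanishes before $\theta_n$. Put
$$R_t=\int\big(1+\Phi(U^n_t)\big)\,\phi\,dy.$$
Up to time $\theta$ we have $U^n\ge-1$ on $[-2,2]$, and hence $0\le R\le28$. Itô's formula and integration by parts give, before $\theta_n$,
$$dR_t=\frac12\int\Phi(U^n_t)\,\phi''\,dy\,dt-\frac12\int\Phi''(U^n_t)\,(\partial_yU^n_t)^2\phi\,dy\,dt+dN_t,$$
where $N$ is a continuous local martingale with
$$\frac{d\langle N\rangle_t}{dt}=\int\big[\rho_n*(\Phi'(U^n_t)\phi)\big]^2(1-\eta)\,\sigma(X_t)^2\,dz\ \ge\ \int_{-1}^1\sigma(X_t)^2\mathbf 1_{\{X_t\le2\}}\,dz.$$
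For the last inequality, note that by (5.2) the convolution equals $1$ at every $z\in[-1,1]$ with $X_t(z)\le2$.

The first drift term of $R$ is bounded, and the second is nonnegative. Since $0\le R\le28$,
$$d(R_t^2)\ge-C\,dt+2R_t\,dN_t+d\langle N\rangle_t.$$
After localization this gives $\mathbb E\langle N\rangle_{\theta_n}\le C$. Letting $n\to\infty$, we conclude that
$$\mathbb E\int_0^\theta\!\!\int_{-1}^1\sigma(X)^2\mathbf 1_{\{X\le2\}}\,dz\,dt\le C. \tag{5.3}$$

*Step 3: restarting.* Repeat the construction from time $\theta$, and continue in this way. By (5.1), the expected number of rounds that begin before time $1$ is at most $2(1+\delta^{-1})$. The bound (5.3) holds conditionally in each round. Summing over the rounds proves the proposition. ∎

## 6. Proof of Proposition 3.3

By shifting and conditioning, take $t=x=0$. Put
$$\mu=m_{4T}(0,0)\le\varepsilon,\qquad Z=m_1(T,0),\qquad d=T^{3/5},\qquad I=[-d,d],\qquad\kappa=T^{-4/5}.$$
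The Gaussian variable $2\kappa W([0,T]\times I)$ has variance $8$. Define $\mathbb P'$ by
$$\frac{d\mathbb P'}{d\mathbb P}=\exp\big(-2\kappa W([0,T]\times I)-4\big).$$
By Girsanov's theorem, under $\mathbb P'$ the equation acquires the drift $-2\kappa\mathbf 1_I\sigma(X)$ on $[0,T]$. The bound (1.3) persists by the Cauchy–Schwarz inequality. Hölder's inequality gives
$$\mathbb EZ^q\le e^4(\mathbb E'Z)^q. \tag{6.1}$$

The mean $\bar X=\mathbb E'X$ solves
$$\partial_s\bar X=\tfrac12\Delta\bar X-\kappa\mathbf 1_I\bar X+\kappa\mathbf 1_I\,\mathbb E'[X-2\sigma(X)],$$
and $z-2\sigma(z)\le z^2$ for all $z\ge0$. By the Feynman–Kac formula,
$$\mathbb E'Z\le\int X_0\,\varphi\,dy+\int_0^T\!\!\int_I\mathbb E'X_s(y)^2\,dy\,ds, \tag{6.2}$$
where, for a Brownian motion $B$,
$$\varphi(y)=\mathbf E_y\Big[e^{-\kappa\int_0^T\mathbf 1_I(B_s)\,ds}\,p_1(B_T)\Big].$$

We bound $\varphi$ using $p_{T+1}(y)\le2e^{-y^2/(8T)}p_{4T}(y)$. For $|y|\ge d$, simply use $\varphi\le p_{T+1}$. For $|y|<d$, paths that stay in $I$ contribute at most $e^{-\kappa T}p_{T+1}(y)$. By the strong Markov property, the other paths contribute at most
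$$\sup_{s\le T+1}p_s(d)=p_{T+1}(d)\le2e^{-d^2/(8T)}p_{4T}(y),$$
provided $d^2\ge T+1$. Since $\kappa T=d^2/T=T^{1/5}$, we get $\varphi\le4e^{-T^{1/5}/8}p_{4T}$ on $\mathbb R$.

For the second term of (6.2), Lemma 3.1 gives
$$\mathbb E'X_s(y)^2\le C(T)\big(m_s(0,y)^2+\varepsilon\,m_s(0,y)\big).$$
By (3.1), $m_s(0,y)\le C(T)s^{-1/2}\mu$ on $I$. Also
$$\int_Im_s(0,y)\,dy\le C(T)\int p_{4T-s}(y)\,m_s(0,y)\,dy=C(T)\mu.$$
Since $\mu\le\varepsilon$, (6.2) becomes
$$\mathbb E'Z\le\big(4e^{-T^{1/5}/8}+C(T)\varepsilon\big)\mu.$$

For all large $T$ we have $e^4(5e^{-T^{1/5}/8})^q\le1/T$. Given such a $T$, choose $\varepsilon\le1/(16\sqrt T)$ with $C(T)\varepsilon\le e^{-T^{1/5}/8}$. Then (6.1) gives $\mathbb EZ^q\le\mu^q/T$. ∎
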